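# Compressed matrix multiplication up to inner dimension $\sqrt N$, and sparse products in time $m^{4/3-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\eta>0$ there is an $\varepsilon>0$ such that the product of an $N\times\sqrt N$ matrix and a $\sqrt N\times N$ matrix can be compressed in time $O(N^{2-\varepsilon})$, so that any entry can then be recovered exactly in time $O(N^\eta)$. This was previously known for inner dimension up to $N^{0.12}$. The exponent $1/2$ cannot be raised without improving dense rectangular matrix multiplication. As a consequence, sparse matrices with $m$ nonzero entries in the input and output can be multiplied in time $O(m^{4/3-\varepsilon})$. The same holds for Pagh's problem of approximating the largest entries of a product. Earlier algorithms need time $m^{4/3}$ even if $\omega=2$.

## 1. Introduction

Pagh [P] asked how quickly one can compute a compressed representation of a matrix product without computing the product. Suppose that $n\times n$ matrices $A,B$ have $m_{\rm in}$ nonzero entries in total. In time $\tilde O(m_{\rm in}+nk)$, his algorithm represents a matrix $C$ with

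$$\|AB-C\|_\infty\le k^{-1/2}\,\|(AB)_{-k}\|_F, \tag{1}$$

where $(AB)_{-k}$ is $AB$ with its $k$ largest entries set to zero. In particular, $C=AB$ when $k$ is at least the number $m_{\rm out}$ of nonzero entries of $AB$.

### 1.1 Best previous results

**Dense products.** OpenAI [O] proved $\omega\le 9/4$. Uznański [U] extended the method to rectangular products. Amanov, van den Berg and Zuiddam [ABZ] proved these bounds over every field:

$$\omega(1,\kappa,1)\le 1+\kappa+\frac1{4\kappa}\qquad(\kappa\ge 1/2). \tag{2}$$

Here $\omega(a,b,c)$ is the exponent of the rank of $\langle n^a,n^b,n^c\rangle$, the product of an $n^a\times n^b$ matrix and an $n^b\times n^c$ matrix. In particular, $\omega(1,\frac12,1)=2$.

**Sparse products.** Put $m=m_{\rm in}+m_{\rm out}$. Combined with (2), the algorithm of Abboud, Bringmann, Fischer and Künnemann [ABFK] takes time $m^{4/3+o(1)}$. This would not improve even if $\omega=2$, and they suggested that $4/3$ is the true exponent. Bringmann, Fischer and Nakos [BFN] reduced problem (1) to exact sparse multiplication, which gives time $(m_{\rm in}+k)^{4/3+o(1)}$.

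**Thin products.** Alman and Vassilevska Williams [AV] showed that an $N\times D\times N$ product with $D=N^\kappa$ and $0<\kappa<0.1204$ can be preprocessed in truly subquadratic time, so that entries can be read in arbitrarily small polynomial time. The offline version, in which the wanted entries are given in advance, underlies their refutation of the 3SUM and APSP hypotheses. Majdoddin [M] extended the range for computing wanted entries to $D\le N^{0.172}$.

**Dynamic inverses.** With (2), Sankowski's algorithm [Sa] maintains a matrix inverse with update time $n^{3/2+o(1)}$ and query time $n^{1/2+o(1)}$. Van den Brand, Nanongkai and Saranurak [BNS] showed that this trade-off is optimal under their $v$-hinted Mv conjecture. That conjecture was refuted in [AV] only for much thinner hints.

### 1.2 New results

The theorems hold over any fixed field, with a field operation counted as one step. Theorems A and B also hold on the word RAM for integers of polynomial magnitude.

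**Theorem A.** For every $\eta>0$ there is an $\varepsilon>0$ with the following property. Given an $N\times D$ matrix $X$ and a $D\times N$ matrix $Y$ with $D\le N^{1/2+\varepsilon}$, a deterministic algorithm builds in time $O(N^{2-\varepsilon})$ a data structure that returns any entry of $XY$ in time $O(N^\eta)$.

Thus any $N^{2-\Omega(1)}$ entries can be computed in truly subquadratic time. If the theorem held with some $\kappa>1/2$ in place of $1/2$, querying all entries would compute an $N\times N^\kappa\times N$ product in time $O(N^{2+\eta})$ for every $\eta>0$. So Theorem A covers the whole range in which dense multiplication is known to have exponent $2$.

**Theorem B.** There is an $\varepsilon>0$ such that:

1. A sparse product with $m_{\rm out}\ge1$ can be computed, with high probability, in time $\tilde O(m\cdot m_{\rm out}^{1/3-\varepsilon})$, and in time $O(m^{4/3-\varepsilon})$.
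2. Sparse Boolean products can be computed deterministically in time $O(m^{4/3-\varepsilon})$.
3. For real matrices, guarantee (1) can be achieved with high probability in time $\tilde O((m_{\rm in}+k)\,k^{1/3-\varepsilon})$.

**Theorem C.** There is an $\varepsilon>0$ such that the inverse of an $n\times n$ matrix can be maintained under entry updates that keep it nonsingular, with preprocessing time $O(n^{2.26})$, amortized update time $O(n^{3/2-\varepsilon})$, and entry query time $O(n^{1/2-\varepsilon})$.

The constants $\varepsilon$ are very small, and we do not compute them. The algorithms are not practical.

### 1.3 Method and credit

We seek a bilinear algorithm for $\langle n,\sqrt n,n\rangle$ with about $n^2$ products, almost all of which contribute to few outputs. To find one, we apply Strassen's duality in a semiring where copying an output is not free. Each character of this semiring charges $w^\theta$ for making $w$ copies, for some $\theta\in[0,1]$. Using (2) as a black box loses $2\theta$ in the exponent, whereas we need a loss of $o(\theta)$ as $\theta\to0$.

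The main new tool is an inequality for copying only some of the outputs (Lemma 4). It implies that changing the output basis of a convolution costs much less than $\theta$. We then reorganize the proof of [O] so that it uses few changes of basis.

The separation argument in Lemma 8 is from [O]. Lemma 9 merges the concavity and tripling degenerations of [O] into one step. Storing the widely used products and computing the others on demand is an idea of [AV]. Triangular factorization is used for a related purpose in work on the non-rigidity of Kronecker powers [A], and asymptotic spectra were applied to circuit sparsity in [AL]. Section 7 follows the reduction of [ABFK].

## 2. Tensors without copying

Let $\mathbb F$ be the algebraic closure of a prime field. A *tensor* is a bilinear map $T(x,y)$ on finite-dimensional spaces with values in $\mathbb F^I$, for a finite set $I$ of *outputs*. We also regard it as the trilinear form $\sum_{i\in I}z_iT_i(x,y)$, with legs $X,Y,Z$. We write $T|_J$ for $T$ with only the outputs in $J$, and put $T^\top(x,y)=T(y,x)$. Logarithms are natural.

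Define $T\le S$ to mean that

$$T(x,y)=C\,S(Ax,By)$$

for linear maps $A,B,C$, where **each column of $C$ has at most one nonzero entry**. Inputs may be transformed arbitrarily. Outputs may be deleted, scaled, permuted and added together, but not copied.

This preorder is compatible with $\oplus$ and $\otimes$. Identifying equivalent tensors gives a commutative semiring, in which the integer $r$ is the direct sum of $r$ scalar products. The preorder induces the usual order on these integers, and every nonzero $T$ satisfies $1\le T\le r$ for some $r$. These are the hypotheses of Strassen's duality theorem.

A *character* is a monotone semiring homomorphism $\lambda$ to $\mathbb R_{\ge0}$.

**Duality** ([St]; [Z, Theorem 2.12]). If $\lambda(T)\le\lambda(S)$ for every character $\lambda$, then $T^{\otimes\nu}\le 2^{o(\nu)}\cdot S^{\otimes\nu}$ as $\nu\to\infty$.

With sums over $1\le i\le w$, define

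$$B_X(w)=x\sum y_iz_i,\quad B_Y(w)=y\sum x_iz_i,\quad B_Z(w)=z\sum x_iy_i,\quad {\rm Copy}(w)=xy\sum z_i .$$

Each family is multiplicative and monotone in $w$, and lies between $1$ and $w$. A character therefore takes the values $w^{p_X},w^{p_Y},w^{p_Z},w^\theta$ on them, with all four exponents in $[0,1]$. Put

$$p=\frac{p_X+p_Y}2,\qquad g=2p+\frac{p_Z}2-2 .$$

Since $\langle n,d,n\rangle=B_X(n)\otimes B_Y(n)\otimes B_Z(d)$, we have $\lambda(\langle n,\sqrt n,n\rangle)=n^{2+g}$ for square $n$.

For a leg $W$, the *shared sum* $T_1\boxplus_WT_2$ is the sum of two forms that use the same variables on leg $W$ and disjoint variables on the other two legs.

**Lemma 1.** Let $\lambda$ be a character.

(a) If sets $J_i$ cover the outputs of $T$, then $\lambda(T)\le\sum_i\lambda(T|_{J_i})$.

(b) If $T$ has ordinary rank $R$ and $w$ outputs, then $\lambda(T)\le Rw^\theta$.

(c) Give integer weights to the variables of $S$ so that every monomial has total weight at least $0$. Let $T$ be the part of weight $0$; we say that $S$ *degenerates* to $T$. Then $\lambda(T)\le\lambda(S)$.

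*Proof.* Parts (a) and (b) follow from $T\le\bigoplus_iT|_{J_i}$ and $T\le R\cdot{\rm Copy}(w)$.

For (c), multiply each variable by $\delta^{\rm weight}$. The resulting tensor $S_\delta$ is equivalent to $S$ for $\delta\ne0$. The power $S_\delta^{\otimes\nu}$ is a polynomial in $\delta$ of degree $O(\nu)$ with constant term $T^{\otimes\nu}$. Interpolation only scales and adds outputs, so $T^{\otimes\nu}\le O(\nu)\cdot S^{\otimes\nu}$. Apply $\lambda$ and take $\nu$-th roots. ∎

**Lemma 2.** Every character satisfies $g\le2\theta-p_Z^2/8$. Consequently, if $g>0$, then $\theta>0$ and

$$p_Z\le4\sqrt\theta,\qquad (1-p_X)+(1-p_Y)\le2\sqrt\theta. \tag{3}$$

*Proof.* By (2), $\omega(1,\frac12+s,1)\le2+2s^2$ for $s\ge0$. Lemma 1(b) gives $2+g+sp_Z\le2+2s^2+2\theta$. Take $s=p_Z/4$. For (3), note that $(1-p_X)+(1-p_Y)=p_Z/2-g$. ∎

Sections 3–5 prove the following improvement.

**Proposition 3.** There is an absolute constant $C$ such that every character with $0<\theta\le1/C$ satisfies

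$$g\le C\,\theta^{7/6}\log^3(1/\theta).$$

## 3. The cost of changing the output basis

Let $T[J,w]$ denote $T$ with each output in $J$ repeated $w$ times.

**Lemma 4 (partial copying).** For every character,

$$\lambda(T[J,w])\le\lambda(T)+(w^\theta-1)\,\lambda(T|_J).$$

*Proof.* Let $S_j$ be $T^{\otimes\nu}$ restricted to the outputs that have exactly $j$ of their $\nu$ coordinates in $J$. Then

$$T[J,w]^{\otimes\nu}\le\bigoplus_{j=0}^\nu{\rm Copy}(w^j)\otimes S_j .$$

Fix $l\le j$. A uniformly random $l$-subset of $[\nu]$ lies in a given $j$-subset with probability $q=\binom jl/\binom\nu l$. Take $\lceil\nu/q\rceil\le(\nu+1)/q$ independent samples. Since $2^\nu e^{-\nu}<1$, for some outcome every $j$-subset contains a sample.

For each sample, consider the outputs of $T^{\otimes\nu}$ whose coordinates at the sampled positions lie in $J$. They form a copy of $(T|_J)^{\otimes l}\otimes T^{\otimes(\nu-l)}$, and these sets cover the outputs of $S_j$. By Lemma 1(a),

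$$\binom jl\lambda(S_j)\le(\nu+1)\binom\nu l\lambda(T|_J)^l\lambda(T)^{\nu-l}.$$

Multiply by $(w^\theta-1)^l$ and sum over $0\le l\le j$. This gives

$$w^{\theta j}\lambda(S_j)\le(\nu+1)\bigl(\lambda(T)+(w^\theta-1)\lambda(T|_J)\bigr)^\nu .$$

Now sum over $j$, take $\nu$-th roots, and let $\nu\to\infty$. ∎

Suppose that the outputs of $T$ are divided into $s\ge2$ blocks of equal length, so that $T=(T_1,\dots,T_s)$. For $G\in GL_s(\mathbb F)$, let $GT$ be the tensor with blocks $\sum_jG_{ij}T_j$. Suppose that $\mu>0$ satisfies

$$\lambda\Bigl(\sum_ic_iT_i\Bigr)\le\mu\qquad\text{for all }c\in\mathbb F^s. \tag{4}$$

Then $GT$ also satisfies (4). Define the *deficiency* $d(T)=1-\lambda(T)/(s\mu)$. It lies in $[0,1]$ by Lemma 1(a).

**Lemma 5.** Put $\ell=2\lceil\log_2s\rceil$. For every $G\in GL_s(\mathbb F)$ and every integer $w\ge1$,

$$d(GT)\ge w^{-\theta\ell}d(T)-\ell\theta s/w .$$

*Proof.* Call $G$ a *shear* if there is a partition $[s]=I\sqcup J$ such that $G$ fixes the blocks in $I$ and adds linear combinations of them to the blocks in $J$.

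Let $T'=GT$ for a shear $G$. Then $T'[I,w]\le T[I,w+s]$, since the $s$ extra copies supply the additions. Also, ${\rm Copy}(w)\otimes T'$ is obtained from $T'[I,w]$ by repeating the blocks in $J$ $w$ times. Two applications of Lemma 4 give

$$w^\theta\lambda(T')\le\lambda(T'[I,w])+(w^\theta-1)|J|\mu\le\lambda(T)+\bigl((w+s)^\theta-1\bigr)s\mu .$$

Divide by $w^\theta s\mu$ and use $(1+s/w)^\theta\le1+\theta s/w$. We obtain

$$d(T')\ge w^{-\theta}d(T)-\theta s/w .$$

A unitriangular $s\times s$ matrix is a product of $\lceil\log_2s\rceil$ shears. Indeed, split it into halves,

$$\begin{pmatrix}A&B\\0&D\end{pmatrix}=\begin{pmatrix}A&0\\0&D\end{pmatrix}\begin{pmatrix}1&A^{-1}B\\0&1\end{pmatrix},$$

and recurse on $A$ and $D$ simultaneously, using that a direct sum of shears is a shear.

Finally, every invertible matrix is a product of a permutation matrix, a diagonal matrix and two unitriangular matrices. Permutation and diagonal matrices preserve $\lambda$. Applying the bound for shears $\ell$ times proves the lemma. ∎

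## 4. Convolutions

In Sections 4 and 5, fix a character with $g>0$ and with $\theta$ below a small absolute constant. Thus (3) holds. Put

$$\Lambda=\log(1/\theta),\qquad \xi=\theta^{3/2}\Lambda^3 .$$

Choose $r\in\{3,5\}$ different from the characteristic, and let $Q$ be the least power of $r$ with $Q\ge1/\theta$. Implied constants are absolute, except in $O_\theta(\cdot)$.

We use three families of tensors. Their inputs are polynomials $x,y$ in a variable $t$, and their outputs are coefficients in the monomial basis.

- $P(a,b)$ is the product of polynomials with $a$ and $b$ coefficients. It has $a+b-1$ outputs.
- $M(a,c)$ is the middle product. Here $x$ has $a$ coefficients and $y$ has $a+c-1$. The $c$ outputs are the coefficients of $xy$ in degrees $a-1,\dots,a+c-2$.
- ${\rm Cyc}(n)$ is multiplication modulo $t^n-1$.

As a trilinear form, $M(a,c)$ is $P(a,c)$ with legs $Y,Z$ exchanged and the coefficients of $x$ reversed.

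Call a tensor *standard with block length $k$* if it is ${\rm Cyc}(n)$, $B_X(L)\otimes P(a,b)$ or $B_X(L)\otimes M(a,c)$, and the following hold:

- $Q$ divides $k$, and $L\le Q$.
- Those of $n,a,b,c$ that occur lie in $[Qk,Q^2k]$.
- The number of outputs of the convolution ($n$, $a+b-1$ or $c$) is divisible by $k$.

Its blocks are the runs of $k$ consecutive outputs in each copy of the convolution.

**Lemma 6.** If $T$ is standard and $G$ is invertible, then $|\log\lambda(GT)-\log\lambda(T)|=O(\xi)$.

*Proof.* There are $s\le2Q^3$ blocks. Put $k_0=k/Q$ and $U=M(k_0,k)$.

*Step 1: a bound for (4).* A block consists of $k$ consecutive coefficients of a product $xy$, with $y$ extended periodically in the cyclic case. Cut $x$ into at most $Q^3$ pieces of $k_0$ coefficients. This writes the block as a sum of at most $Q^3$ copies of $U$, evaluated at linear functions of the inputs. Every linear combination of blocks is therefore $\le B_Z(2Q^6)\otimes U$. So (4) holds with

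$$\mu=(2Q^6)^{p_Z}\lambda(U).$$

Cutting the second input of $U$ into pieces in the same way gives $U\le B_Z(Q+1)\otimes U^\top$. By (3), both $\lambda(U)$ and $\lambda(U^\top)$ are at least $(1-O(\sqrt\theta\Lambda))\mu$.

*Step 2: the deficiency is small.* In $M(k_0,c')$, runs of $k$ outputs whose starting points are $k+k_0$ apart use disjoint coefficients of $y$. Hence

$$M(k_0,c')\ge B_X\bigl(\lfloor c'/(k+k_0)\rfloor\bigr)\otimes U .$$

Together with its transpose and (3), this gives, for $Qk/2\le c'\le Q^2k$,

$$\lambda(M(k_0,c')),\ \lambda(M(k_0,c')^\top)\ \ge\ \bigl(1-O(\sqrt\theta\Lambda)\bigr)\frac{c'}k\,\mu . \tag{5}$$

Keeping only the lowest $k_0$ coefficients of $x$ shows that

$$M(a,c)\ge M(k_0,c),\qquad {\rm Cyc}(n)\ge M(k_0,n-k_0+1).$$

For $P(a,b)$, write $x=x'+x''$ and $y=y'+y''$, where $x'$ consists of the lowest $k_0$ terms of $x$ and $y''$ of the highest $k_0$ terms of $y$. Keep only the outputs with degrees in

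$$[k_0-1,\ b-k_0-1]\quad\text{or}\quad[b+k_0-1,\ a+b-k_0-1].$$

Of these two intervals, $x'y'$ meets only the first, $x''y''$ meets only the second, and $x'y''$ meets neither. Give weight $1$ to $x''$ and $y'$, weight $0$ to $x'$ and $y''$, and weight $-1$ to the outputs. This removes $x''y'$ and leaves

$$M(k_0,b-2k_0+1)\oplus M(k_0,a-2k_0+1)^\top .$$

In each of the three cases we have kept a $1-O(1/Q)$ fraction of the outputs. Also $\lambda(B_X(L))\ge(1-O(\sqrt\theta\Lambda))L$. So (5) gives $d(T)=O(\sqrt\theta\Lambda)$.

*Step 3.* Apply Lemma 5 with $w=sQ$, both to $(T,G)$ and to $(GT,G^{-1})$. Since $\ell=O(\Lambda)$ and $w^{\theta\ell}=1+O(\theta\Lambda^2)$, we get

$$|d(GT)-d(T)|=O\bigl(\theta\Lambda^2d(T)+\theta\Lambda/Q\bigr)=O(\xi).$$

Both deficiencies are below $1/2$, and the claim follows. ∎

**Lemma 7.** There is a $\gamma$ with $0\le\gamma=O(\xi)$ such that $\lambda({\rm Cyc}(n))=O_\theta(n^{1+\gamma})$ for all powers $n$ of $Q$.

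*Proof.* Let $k\ge Q$ be a power of $Q$, and let $T_0,\dots,T_{Q-1}$ be the blocks of ${\rm Cyc}(Qk)$. For a $Q$-th root of unity $\alpha$, the combination $\sum_j\alpha^jT_j$ is $xy\bmod(t^k-\alpha)$. Rescaling $t$ by a $k$-th root of $\alpha$ shows that this combination is $\le{\rm Cyc}(k)$. The matrix $(\alpha^j)_{\alpha,j}$ is invertible, so Lemma 6 gives

$$\lambda({\rm Cyc}(Qk))\le e^{O(\xi)}\,Q\,\lambda({\rm Cyc}(k)).$$

Iterating this proves the lemma. ∎

Let $H(q)=-q\log q-(1-q)\log(1-q)$.

**Lemma 8.** For every leg $W$, all nonzero $T_1,T_2$ sharing that leg, and every rational $q\in(0,1)$,

$$\log\lambda(T_1\boxplus_WT_2)\ge(p_W-\gamma)H(q)+q\log\lambda(T_1)+(1-q)\log\lambda(T_2).$$

*Proof.* Take $\nu$ with $q\nu$ an integer, and put $R=\binom\nu{q\nu}$. Deleting variables on the two unshared legs of $(T_1\boxplus_WT_2)^{\otimes\nu}$ leaves a form

$$S=\sum_{j=1}^RS_j(f,u_j,v_j).$$

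Here $f$ denotes the variables on leg $W$, the groups $u_j,v_j$ are disjoint, and each $S_j$ is equivalent to $T_1^{\otimes q\nu}\otimes T_2^{\otimes(1-q)\nu}$.

Choose a power $n$ of $Q$ in $[3R,3QR]$. Up to a permutation of the outputs,

$$S\otimes{\rm Cyc}(n)=\sum_j\ \sum_{i+i'+i''\equiv0\ ({\rm mod}\ n)}S_j(f^{i},u_j^{i'},v_j^{i''}),$$

where superscripts index separate copies of the variables. Keep only $f^{2l}$, $u_j^{a-2j}$ and $v_j^{-b}$ with $l,a,b\in[R]$. Give them weights $l^2$, $ja-j^2$ and $-jb$, respectively.

Since $n\ge3R$, a surviving term satisfies $a-b=2(j-l)$ over the integers. Its weight is therefore $(j-l)^2$. The part of weight $0$ has $l=j$ and $a=b$, so it equals $\bigoplus_jB_W(R)\otimes S_j$. No output was copied, whichever leg $W$ is. Lemmas 1(c) and 7 give

$$\lambda(T_1\boxplus_WT_2)^\nu\cdot O_\theta(R^{1+\gamma})\ge R^{1+p_W}\lambda(T_1)^{q\nu}\lambda(T_2)^{(1-q)\nu}.$$

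Take logarithms, divide by $\nu$, and let $\nu\to\infty$. ∎

The next lemma is an identity of trilinear forms, so it can be used with the legs permuted.

**Lemma 9.** Let $a,b,c,h,L$ be positive integers with $Lh=a+b+c-1$. After invertible changes of basis on legs $Y$ and $Z$, the form $B_X(L)\otimes P(a,b+h)$ degenerates to

$$\bigl(B_X(L+1)\otimes P(a,b)\bigr)\boxplus_XM(a,c).$$

If $k$ divides both $h$ and the dimension of leg $Y$ (respectively $Z$) of $P(a,b+h)$, then the change on that leg has the form $G\otimes I_k$ with respect to runs of $k$ consecutive coefficients.

*Proof.* Let $V_n$ be the space of polynomials of degree less than $n$. Let $n\in\{b,\,a+b-1\}$, so that $n<Lh$. Define

$$\partial:V_n^{L+1}\to V_{n+h}^L,\qquad\partial(f_0,\dots,f_L)=(f_l-t^hf_{l-1})_{l=1}^L .$$

Let $\pi:V_{n+h}^L\to\mathbb F^{Lh-n}$ send $(y_1,\dots,y_L)$ to the coefficients of $\sum_lt^{(L-l)h}y_l$ in degrees $n,\dots,Lh-1$.

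For $y=\partial f$, this sum telescopes to $f_L-t^{Lh}f_0$, so $\pi\partial=0$. If $\partial f=0$, then $f_L=t^{Lh}f_0$, which forces $f_0=0$ and hence $f=0$. So $\partial$ is injective.

Define a right inverse $\iota$ of $\pi$ by sending the coordinate of degree $(L-l)h+i$, where $0\le i<h$, to the monomial $t^i$ in component $l$. The map $(f,v)\mapsto\partial f+\iota v$ is then injective. It is bijective because $(L+1)n+(Lh-n)=L(n+h)$.

Use $(f,v)$ as coordinates on the second input, with $n=b$, and on the output, with $n=a+b-1$. Multiplication by $x\in V_a$ commutes with $\partial$, and $\pi(xy)$ is the middle product of $x$ and $\pi(y)$. In these coordinates the tensor is therefore

$$(x,(f,v))\mapsto\bigl(xf+E(x,v),\ M(a,c)(x,v)\bigr)$$

for some bilinear map $E$. Give weight $1$ to $v$, weight $-1$ to the second group of outputs, and weight $0$ to everything else. This removes $E$ and gives the stated degeneration.

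If $k$ divides $n$ and $h$, then $\partial$ and $\iota$ act on whole runs of $k$ coefficients. So the coordinate map has the form $G\otimes I_k$, as do its inverse and its transpose. ∎

## 5. Proof of Proposition 3

We may assume $g>0$. The map $T\mapsto\lambda(T^\top)$ is also a character. It has the same $\theta$, $p_Z$ and $g$, with $p_X$ and $p_Y$ exchanged. We apply Section 4 to both characters and average. Define

$$\psi(T)=\tfrac12\log\lambda(T)+\tfrac12\log\lambda(T^\top)-p\log(\text{number of outputs of }T).$$

In this section write $m=a+b-1$, and define the potential

$$\Psi(a,b,c)=\frac{m\,\psi(P(a,b))+c\,\psi(M(a,c))}{m+c}.$$

Let $h\ge Q^2$ be a power of $r$. In the three moves below, we assume that $h$ divides $m$ and $c$, that all length parameters lie in $[h,Qh]$, and that $L\le Q$. Lemma 6 then applies with block length $k=h/Q$.

**Move 1: increase $b$.** Put $L=(m+c)/h$ and

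$$q=\frac{(L+1)m}{L(m+h)},\qquad\text{so that}\qquad 1-q=\frac c{L(m+h)}.$$

Lemmas 9, 6 and 8 give

$$\begin{aligned}\log\lambda(P(a,b+h))\ge{}&p_X\bigl(H(q)+q\log(L+1)-\log L\bigr)\\&+q\log\lambda(P(a,b))+(1-q)\log\lambda(M(a,c))-O(\xi).\end{aligned}$$

The coefficient of $p_X$ equals $\log(m+h)-q\log m-(1-q)\log c$. Averaging over the two characters therefore gives

$$\psi(P(a,b+h))\ge q\,\psi(P(a,b))+(1-q)\,\psi(M(a,c))-O(\xi).$$

Multiply by $m+h$, add $c\,\psi(M(a,c))$, and divide by $m+c+h=(L+1)h$. The result is

$$\Psi(a,b+h,c)\ge\Psi(a,b,c)-O(\xi). \tag{6}$$

**Move 2: increase $c$.** Use Lemma 9 with $b,c$ exchanged and with legs $Y,Z$ exchanged. It takes $B_X(L)\otimes M(a,c+h)$ to $(B_X(L+1)\otimes M(a,c))\boxplus_XP(a,b)$. The same calculation, with the roles of $m$ and $c$ exchanged, gives

$$\Psi(a,b,c+h)\ge\Psi(a,b,c)-O(\xi). \tag{7}$$

**Move 3: exchange $a$ and $b$ when $b=a+h$.** Put $L=(2a+c-1)/h$. Use Lemma 9 with parameters $(c,a,a)$, assigning its legs $(X,Y,Z)$ to $(Z,X,Y)$. It takes $B_Z(L)\otimes M(a+h,c)$ to

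$$\bigl(B_Z(L+1)\otimes M(a,c)\bigr)\boxplus_ZM(a,c)^\top,$$

and the output basis does not change. Apply Lemma 8 with $q=(L+1)/(L+2)$, for which $H(q)+q\log(L+1)=\log(L+2)$. Since $\psi(T^\top)=\psi(T)$,

$$\psi(M(a+h,c))\ge\psi(M(a,c))+p_Z\log\frac{L+2}L-O(\xi).$$

Also $P(a+h,a)=P(a,a+h)^\top$. With $m=2a+h-1$, we conclude that

$$\Psi(a+h,a,c)\ge\Psi(a,a+h,c)+\frac c{m+c}\,p_Z\log\frac{L+2}L-O(\xi). \tag{8}$$

**Combining the moves.** Let $K$ be the least power of $r$ with $K\ge\theta^{-1/3}$. For odd $n$, put $a=(n+1)/2$ and $\Psi_n=\Psi(a,a,n)$. For

$$n\in\{Kh,\ (K+2)h,\ \dots,\ (rK-2)h\},$$

perform the following five moves:

$$\begin{aligned}(a,a,n)&\to(a,a+h,n)\to(a,a+h,n+h)\to(a+h,a,n+h)\\&\to(a+h,a+h,n+h)\to(a+h,a+h,n+2h).\end{aligned}$$

Throughout, $h$ divides $m$ and $c$. The size conditions hold because $K\ge2$ and $2rK\le Q$ for small $\theta$. In the middle move, $m=c=n+h$ and $Lh=2n+h$. So (6)–(8) give

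$$\Psi_{n+2h}-\Psi_n\ge\frac{p_Z}2\log\frac{2n+3h}{2n+h}-O(\xi).$$

Put $\rho=h/(n+h)=\Theta(1/K)$. Then

$$\log\frac{2n+3h}{2n+h}=\log\frac{1+\rho/2}{1-\rho/2}\ge\rho,\qquad\log\frac{n+2h}n=\log\frac{1+\rho}{1-\rho}=2\rho\,(1+O(\rho^2)).$$

Consequently,

$$\Psi_{n+2h}-\Psi_n\ge\Bigl(\frac{p_Z}4-O\bigl(p_Z/K^2+K\xi\bigr)\Bigr)\log\frac{n+2h}n .$$

By (3) and the choice of $K$, the error term is $O(\theta^{7/6}\Lambda^3)$.

These steps lead from $n=Kh$ to $n=K(rh)$. Replace $h$ by $rh$ and continue. Telescoping gives, for arbitrarily large $n$,

$$\Psi_n\ge\bigl(p_Z/4-O(\theta^{7/6}\Lambda^3)\bigr)\log n-O_\theta(1).$$

On the other hand, $P(a,a)$ and $M(a,n)$ each have $n$ outputs. Both are $\le{\rm Cyc}(n')$ for a power $n'$ of $Q$ in $[3n,3Qn]$. By Lemma 7,

$$\Psi_n\le(1+\gamma-p)\log n+O_\theta(1).$$

Letting $n\to\infty$ gives $g/2=p+p_Z/4-1\le O(\theta^{7/6}\Lambda^3)$. ∎

## 6. The data structure

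A *term* is a bilinear map $a(x)b(y)c$, where $a,b$ are linear forms and $c$ is a vector. It *touches* the outputs at which $c$ is nonzero.

**Proposition 10.** For every $\sigma\in(0,1)$ there is a $\tau\in(0,1/2)$ such that, for arbitrarily large squares $n$,

$$\langle n,\sqrt n,n\rangle={\rm Lo}+{\rm Hi},$$

where:

- ${\rm Hi}$ is a sum of at most $n^{2-\tau}$ terms.
- ${\rm Lo}$ is a sum of at most $n^{2+\sigma\tau/2}$ terms, and each output is touched by at most $n^\sigma$ of them.

*Proof.* Choose $0<\beta\le\sigma^2/36$ with $1/\beta$ an integer. By Lemma 2 and Proposition 3, there is a $\theta_0>0$, with $1/\theta_0$ an integer, such that $\theta\le\theta_0$ implies $g\le\beta\theta$. Put $\vartheta=\theta_0/3$. Let $n_0$ be a power of $4^{1/\beta}$ with $n_0^{\beta\vartheta}\ge4$.

Every character satisfies

$$\lambda(\langle n_0,\sqrt{n_0},n_0\rangle)\le\lambda\Bigl(n_0^2\cdot{\rm Copy}(n_0^\beta)\ \oplus\ {\rm Copy}(n_0^{3/\theta_0})\Bigr).$$

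Indeed, the first summand suffices when $\theta\le\theta_0$. The second suffices otherwise, because $2+g\le3$.

By duality, for $n=n_0^\nu$ and large $\nu$, we have $\langle n,\sqrt n,n\rangle\le\bigoplus_j{\rm Copy}(w_j)$, where

$$\sum_jw_j^\vartheta\le2^{o(\nu)}\bigl(n_0^{2+\beta\vartheta}+n_0\bigr)^\nu\le n^{2+2\beta\vartheta}.$$

By the definition of $\le$, this expresses $\langle n,\sqrt n,n\rangle$ as a sum of terms, the $j$-th of which touches at most $w_j$ outputs.

Call a term *high* if $w_j>n^{\sigma/3}$, and *low* otherwise. There are at most $n^{2+2\beta\vartheta}$ low terms and at most $n^{2+2\beta\vartheta-\sigma\vartheta/3}$ high terms. By averaging, at least half of the outputs are touched by at most $2n^{2\beta\vartheta+\sigma/3}\le n^\sigma$ low terms. Call these outputs *good*.

Cyclically shifting the row and column indices gives another decomposition, with a shifted set of good outputs. A random shift makes any given output good with probability at least $1/2$. Hence there are $O(\log n)$ shifts such that every output is good in at least one of them.

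Assign each output to one such shift. In each shifted decomposition, zero the coordinates of the outputs not assigned to it, and then add the decompositions. Every output is now touched by at most $n^\sigma$ low terms, and the numbers of terms have grown by a factor of $O(\log n)\le n^{\beta\vartheta}$.

The required bounds hold with $\tau=\sigma\vartheta/6$, because $3\beta\vartheta\le\sigma\tau/2$. ∎

**Proof of Theorem A.** Assume $\eta<1$, and put $\sigma=\eta/6$. Fix one decomposition from Proposition 10, with a constant $n$ so large that $n^{\sigma\tau/8}\ge2$. Put $R_0=n^{2+\sigma\tau/2}$ and $R_1=n^{2-\tau}$, so that

$$n^{3/2}\le R_1\le n^2\le R_0 .$$

First suppose that $D\le\sqrt N$. By padding, assume $N=n^\nu$ and $D=\sqrt N$. Then

$$\langle N,\sqrt N,N\rangle=\sum_{S\subseteq[\nu]}T_S,$$

where $T_S$ is the tensor product with ${\rm Hi}$ at the positions in $S$ and ${\rm Lo}$ elsewhere.

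Regard each input as an array with $\nu$ axes of length $n^{3/2}$. To *encode* an axis, apply along it the constant-size matrix of the linear forms $a$ (or $b$) of the corresponding factor. To *decode* an axis, apply the matrix of the vectors $c$. Thus $T_S$ is evaluated by encoding all axes, multiplying the two arrays entrywise, and decoding all axes.

Put $l=\lceil\sigma\nu\rceil$. We treat each $S$ separately.

*Case $|S|\ge l$.* Choose $l$ axes in $S$. In preprocessing, encode all axes, multiply entrywise, and decode all but the chosen axes. Store the result. Any output of $T_S$ is a linear combination of at most $R_1^l$ stored values.

*Case $|S|<l$.* Choose any $l$ axes. In preprocessing, encode the other axes of both inputs, and store the two arrays. A given output is touched by at most $n^{\sigma\nu}R_1^l$ terms of $T_S$, which can be listed from constant-size tables. A query evaluates these terms. Each of their linear forms is a combination of $n^{3l/2}$ stored values.

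In every array that arises, the chosen axes have length at most $R_1$ and the others have length at most $R_0$. Its size is therefore at most

$$R_1^lR_0^{\nu-l}\le N^{2-\sigma\tau/2}.$$

There are $2^\nu\le N^{\sigma\tau/8}$ sets $S$, each needing $O(\nu)$ array operations. So preprocessing takes time $O(N^{2-\sigma\tau/4})$. A query takes time

$$O\bigl(\nu\,2^\nu\,n^{\sigma\nu}R_1^l\,n^{3l/2}\bigr)=O(N^{5\sigma}).$$

Now put $\varepsilon=\sigma\tau/8$. For $D\le N^{1/2+\varepsilon}$, split the inner dimension into $O(N^\varepsilon)$ pieces. Preprocessing then takes time $O(N^{2-\varepsilon})$, and a query takes time $O(N^{5\sigma+\varepsilon})\le O(N^\eta)$.

It remains to account for the coefficients. The fixed decomposition is defined over a finite extension $E$ of the prime field. For inputs in a field $F$, we compute in $F\otimes E$, which has constant dimension over $F$. For integer inputs, we clear denominators. Each value is a polynomially long sum of products, each with $O(\log N)$ fixed constants and at most two inputs as factors. Hence $O(\log N)$ bits suffice. ∎

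## 7. Sparse products

Let $\varepsilon_1\le1$ be a constant given by Theorem A for $\eta=1/4$.

**Lemma 11.** Let $A$ be a $D\times N$ matrix with $D\le\sqrt N$, and let $B$ be an $N\times N$ matrix with $b$ nonzero entries. Then $AB$ can be computed deterministically in time $O(N^{2-\varepsilon_1}+bN^{1/4})$.

*Proof.* Regard a $D\times N$ matrix $Y$ as indeterminate. Preprocessing $(A^\top,Y)$ and making $b$ queries evaluates

$$\sum_{i,j}B_{ij}(A^\top Y)_{ij}=\sum_{k,j}(AB)_{kj}Y_{kj}.$$

For fixed $A$ and $B$, the computation of Section 6 is a linear circuit in $Y$. We can write this circuit down within the stated time. One reverse pass through it computes the coefficient of every $Y_{kj}$. ∎

**Lemma 12.** There is an $\varepsilon_2>0$ with the following property. If $A$ has $x$ rows, $B$ has $z$ columns, and $xz\le s$, then $AB$ can be computed deterministically in time $O((m_{\rm in}+s)s^{1/3-\varepsilon_2})$.

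*Proof.* Put $t=s^{1/3}$ and $\rho=\varepsilon_1/25$. By transposing, assume $x\le z$, so that $x\le t^{3/2}$.

Handle the columns of $A$ with at most $t^{1-\rho}$ nonzero entries directly, in time $O(m_{\rm in}t^{1-\rho}+s)$. At most $m_{\rm in}/t^{1-\rho}$ columns remain. If any remain, then $x>t^{1-\rho}$, and so $z\le t^{2+\rho}$. Divide the remaining inner indices into at most $1+m_{\rm in}/t^{3-\rho}$ groups of size at most $\lceil t^2\rceil$.

*Case $x\le t^{1+12\rho}$.* Apply Lemma 11 to each group, with $N=\lceil t^{2+24\rho}\rceil$. The first term of its cost is $O(t^{4+48\rho-2\varepsilon_1})=O(t^{4-2\rho})$ per group. The second terms sum to $O(m_{\rm in}N^{1/4})\le O(m_{\rm in}t^{1-\rho})$.

*Case $x=t^{1+e}$ with $12\rho<e\le1/2$.* Put $w=t^e$ and $v=t^{1-2e}$. Up to rounding, each group is a product of shape at most

$$\langle vw^3,v^2w^4,v^2w^3\rangle=\langle v,v^2,v^2\rangle\otimes\langle w^3,w^4,w^3\rangle .$$

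By (2) and the symmetry of $\omega(\cdot,\cdot,\cdot)$, we have $\omega(1,2,2)=4$ and $\omega(3,4,3)\le121/16<31/4$. Since $v^4w^8=t^4$, dense block multiplication costs

$$O(v^{4+\rho}w^{31/4})\le O(t^{4+\rho}w^{-1/4})\le O(t^{4-2\rho})$$

per group.

In both cases the total time is $O((m_{\rm in}+s)t^{1-\rho})$. Take $\varepsilon_2=\rho/3$. ∎

**Proof of Theorem B.** Delete unused indices, so that all dimensions are at most $m_{\rm in}$.

*Part 1.* Suppose first that we know a set $S$ containing the support of $AB$. For each $j\ge0$, consider the rows whose number of positions in $S$ lies in $(2^{j-1},2^j]$. There are at most $2|S|/2^j$ such rows.

Hash the columns of $B$ randomly into $2^{j+1}$ buckets, and add the columns within each bucket. The product of the selected rows of $A$ with this matrix has at most $4|S|$ positions, so Lemma 12 applies with $s=4|S|$. An entry in $S$ can be read off whenever no other position of $S$ in its row shares its bucket. This event is checkable and has probability at least $1/2$. So logarithmically many repetitions recover $AB$ with high probability.

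To find such a set $S$, multiply the rows of $A$ by independent random nonzero scalars from a set of sufficiently large polynomial size. If the field is small, use an extension of logarithmic degree. Let $A_j$ be obtained by adding the scaled rows in consecutive groups of $2^j$.

Each entry of $A_jB$ is a linear form in the random scalars. With high probability, none of the nonzero forms vanishes, for any $j$. In that event, the support of a row of $A_jB$ is the union of the supports of the corresponding rows of $AB$. Thus $A_jB$ has at most $m_{\rm out}$ nonzero entries, and it determines a set of at most $2m_{\rm out}$ positions containing the support of $A_{j-1}B$.

Start at the level where $A_j$ has one row, whose product with $B$ takes time $O(m_{\rm in})$. Descend to $j=0$, and undo the scaling. The total time is $\tilde O(m\cdot m_{\rm out}^{1/3-\varepsilon_2})$. Any $\varepsilon<\varepsilon_2$ gives both stated bounds.

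*Part 2.* Since $\omega(\frac12,1,1)=2$, the Boolean equivalence theorem of [ABFK] reads as follows. Sparse Boolean multiplication takes deterministic time $m^{4/3-\Omega(1)}$ if and only if the following problem takes deterministic time $n^{2-\Omega(1)}$. The input is a tripartite graph with parts of sizes $\sqrt n,n,n$ and at most $n^{3/2}$ edges. The task is to decide which edges between the first and third parts lie in triangles. Lemma 11, applied to the biadjacency matrices, solves this problem in time $O(n^{2-\varepsilon_1}+n^{7/4})$.

*Part 3.* The main theorem of [BFN] turns a sparse multiplication algorithm with running time $T(n,m_{\rm in},m_{\rm out})$ into a randomized algorithm for (1) with running time $O(n\log^4n+\log^3n\cdot T(n,m_{\rm in},k))$. Apply it to Part 1. ∎

## 8. Dynamic inverses

**Proof of Theorem C.** Let $\varepsilon_3\le1/16$ be a constant given by Theorem A for $\eta=1/16$. Maintain the inverse as an explicitly stored matrix plus a sum of rank-one corrections. By the Sherman–Morrison formula, an entry update adds one correction. That correction can be computed from one row and one column of the current inverse, using $2n$ entry queries.

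Keep up to $D=\lfloor n^{1/2-\varepsilon_3/2}\rfloor$ corrections in a buffer. When the buffer is full, their sum is an $n\times D\times n$ product. Compress it by Theorem A and empty the buffer. The amortized cost per update is $O(n^{2-\varepsilon_3}/D)=O(n^{3/2-\varepsilon_3/2})$.

After $\lceil n^{3/8}\rceil$ compressions, recompute the inverse in time $O(n^{2.26})$ and discard all corrections. This adds $O(n^{1.42})$ amortized time per update.

A query reads the stored matrix, the buffer and each compressed product. It takes time $O(D+n^{3/8+1/16})=O(n^{1/2-\varepsilon_3/2})$. The theorem follows with $\varepsilon=\varepsilon_3/2$. ∎

**Remark.** Theorems B and C need only a query time polynomially below $\sqrt N$. Because (2) exceeds $2$ only to second order at $\kappa=1/2$, running the structure of [AV] on large matrix blocks should give another route to that weaker statement, possibly with better constants. That route leaves the query time close to $\sqrt N$, so it does not give Theorem A.
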